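\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}

\def\xX{\mathscr{X}}
\def\xY{\mathscr{Y}}
\def\cN{{\mathcal N}}
\def\cU{{\mathcal U}}
\def\BB{{\mathbb B}}
\def\RR{{\mathbb R}}
\def\e{{\rm e}}
\def\vep{\varepsilon}
\def\si{\sigma}
\def\Sing{\operatorname{Sing}}
\def\ind{\operatorname{Ind}}
\def\sv{\operatorname{sv}}

\title{Singular cycles, the weak Palis conjecture for flows\\ and Lyapunov stable chain recurrence classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

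\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a $C^1$ generic vector field on a closed manifold and $C(\si)$ a non-trivial chain recurrence class of a singularity. Gan, Xi, Yang and Zheng showed that $C(\si)$ is a homoclinic class if its singularities are Lorenz-like and it has a partially hyperbolic splitting $E^s\oplus F$ with $\dim F=2$.

We show, with no assumption on the class, that every neighborhood of $C(\si)$ contains a horseshoe. Together with the nonsingular case, due to Xiao and Zheng, this proves the $C^1$ weak Palis conjecture for vector fields in every dimension.

We also remove the restriction on $\dim F$. If $C(\si)$ is Lyapunov stable and has a dominated splitting $E\oplus F$ with $\dim E=\ind(\si)-1$, then it is a singular hyperbolic attractor or contains a periodic orbit of index at least $\ind(\si)$. In both cases it is a homoclinic class. When $\dim F=2$, it is always a singular hyperbolic attractor.
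\end{abstract}

\section{Introduction}

Throughout the paper $M$ is a closed Riemannian manifold of dimension $d\geq 3$, and $\xX^1(M)$ is the space of its $C^1$ vector fields. The chain recurrence class of a singularity $\si$ is written $C(\si)$. It is {\em non-trivial} if $C(\si)\neq\{\si\}$. The Lorenz attractor shows that this can happen robustly, and a basic problem is to find periodic orbits and horseshoes in or near such a class.

In dimension 3, Gan-Yang \cite{GY} proved that for a generic vector field, a non-trivial class $C(\si)$ with a dominated splitting is a homoclinic class. This is the key step in their proof of the weak Palis conjecture for three-dimensional flows. Gan-Xi-Yang-Zheng \cite[Theorem 1.5]{GXYZ} reached the same conclusion in any dimension, for classes whose singularities are Lorenz-like and which have a partially hyperbolic splitting $E^s\oplus F$ with $\dim F=2$. Both proofs use that the return maps are one-dimensional modulo $E^s$. We give arguments that do not need this. They produce horseshoes near an arbitrary non-trivial class $C(\si)$, and they extend the theorem of \cite{GXYZ} to bundles $F$ of any dimension.

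\subsection{Singular cycles and horseshoes}

The {\em index} of a hyperbolic singularity is $\ind(\si)=\dim W^s(\si)$, and that of a hyperbolic periodic orbit is $\ind(\gamma)=\dim W^s(\gamma)-1$. If $\lambda_1\leq\dots\leq\lambda_s<0<\lambda_{s+1}\leq\dots\leq\lambda_d$ are the Lyapunov exponents of $\si$, its {\em saddle value} is $\sv(\si)=\lambda_s+\lambda_{s+1}$. The continuation of $\si$ for a nearby vector field $Y$ is written $\si_Y$, or just $\si$.

\begin{definition}
A hyperbolic singularity $\si$ and a hyperbolic periodic orbit $\gamma$ form a {\em singular cycle} if $W^u(\si)\cap W^s(\gamma)\neq\emptyset$ and $W^u(\gamma)\cap W^s(\si)\neq\emptyset$.
\end{definition}

All our results rest on the following perturbation theorem. The case of negative saddle value follows by reversing time.

\begin{theorem}\label{thm.cycle}
Let $\cU\subset\xX^1(M)$ be open, and let $\si_Y$ be a hyperbolic singularity depending continuously on $Y\in\cU$. Suppose that $C(\si_Y)$ is non-trivial and $\sv(\si_Y)>0$ for all $Y\in\cU$. Then for a dense set of $Y\in\cU$, the singularity $\si_Y$ forms a singular cycle with a periodic orbit $\gamma$ of index $\ind(\si_Y)-1$, and $W^u(\gamma)$ has a transverse intersection with $W^s(\si_Y)$.
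\end{theorem}

\begin{theorem}\label{thm.horseshoe}
Let $X\in\xX^1(M)$ be generic and let $C(\si)$ be a non-trivial chain recurrence class of a singularity. Then every neighborhood of $C(\si)$ contains a hyperbolic periodic orbit together with a transverse homoclinic orbit, and hence a horseshoe.
\end{theorem}

This gives the $C^1$ case of the weak conjecture of Palis \cite{Pa} for flows.

\begin{theorem}\label{thm.palis}
The vector fields that are Morse-Smale or have a hyperbolic periodic orbit with a transverse homoclinic orbit form an open and dense subset of $\xX^1(M)$.
\end{theorem}

For diffeomorphisms the conjecture was proved by Pujals-Sambarino \cite{PS} on surfaces, by Bonatti-Gan-Wen \cite{BGW} in dimension 3, and by Crovisier \cite{Cr10} in general. For flows it was known in dimension 3 \cite{GY}; see also \cite{CY}. In higher dimensions, Xiao-Zheng \cite{XZ} treated classes without singularities, and we use their result. Gan-Yang-Zheng \cite{GYZ} treated Lyapunov stable classes. What remained were the singular classes that are Lyapunov stable for neither $X$ nor $-X$; see \cite{XZh}.

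\subsection{Application to Lyapunov stable classes}

Dominated splittings always refer to the tangent flow $\Phi_t=D\phi_t$, and both bundles are nonzero. A compact invariant set is {\em singular hyperbolic} if it has a dominated splitting $E\oplus F$ such that $E$ is uniformly contracted and the area of $2$-planes in $F$ is uniformly expanded.

\begin{theorem}\label{thm.h-class}
Let $X\in\xX^1(M)$ be generic. Suppose that $C(\si)$ is a non-trivial Lyapunov stable chain recurrence class of a singularity, with a dominated splitting $T_{C(\si)}M=E\oplus F$ such that $\dim E=\ind(\si)-1$. Then
\begin{itemize}
\item either $C(\si)$ is a singular hyperbolic attractor,
\item or $C(\si)$ contains a periodic orbit of index at least $\ind(\si)$.
\end{itemize}
In both cases $C(\si)$ is a homoclinic class.
\end{theorem}

\begin{corollary}\label{cor.codim-two}
Let $X\in\xX^1(M)$ be generic. If a non-trivial class $C(\si)$ has a dominated splitting $E^s\oplus F$ with $E^s$ contracting and $\dim F=2$, then it is a singular hyperbolic attractor and a homoclinic class.
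\end{corollary}

\begin{remark}
The corollary contains \cite[Theorem 1.5]{GXYZ}, which we do not use. Its stronger conclusion was anticipated without proof in a footnote of \cite{GXYZ}; for $d=3$ it is due to \cite{BGY15,GY}. By \cite{GYZ}, non-trivial Lyapunov stable classes of generic vector fields {\em away from homoclinic tangencies} are homoclinic classes. Theorem \ref{thm.h-class} assumes no domination inside $F$, so tangencies are allowed. Classes already known to be singular hyperbolic are studied in \cite{PYY} and, without Lyapunov stability, in \cite{RV}.
\end{remark}

We do not show that the horseshoes of Theorem \ref{thm.horseshoe} lie in $C(\si)$. Thus the following question is left open in general.

\begin{question}
For a generic vector field, is every non-trivial class $C(\si)$ a homoclinic class?
\end{question}

Section \ref{sect.tools} collects the perturbation tools. Theorems \ref{thm.cycle}--\ref{thm.palis} are proved in Section \ref{sect.cycles}, and Theorem \ref{thm.h-class} and its corollary in Section \ref{sect.ls}.

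\section{Connecting lemmas and generic properties}\label{sect.tools}

A vector field is {\em weak Kupka-Smale} if all its critical elements (singularities and periodic orbits) are hyperbolic. Given a compact invariant set $\Gamma$, it is {\em $\Gamma$-avoiding Kupka-Smale} \cite{GXYZ} if the critical elements outside $\Gamma$ are hyperbolic and their invariant manifolds are mutually transverse.

\subsection{Connecting lemmas}

In a fixed flow box, a $C^1$ small perturbation can send a given entry point to any exit point close enough to the original one. For a smooth vector field it can also compose the holonomy, near the central orbit, with a smooth map close to the identity. We call these perturbations {\em elementary}.

We use Wen's uniform version of Hayashi's connecting lemma \cite{Ha,WX,We02}; see \cite{SGW} for the statement for flows.

\begin{lemma}\label{lem.uniform}
Let $z$ be neither singular nor periodic for $Y$, and let $\cU$ be a neighborhood of $Y$. There are $\beta>1$, $L>0$, $\delta_0>0$ and a neighborhood $\cU_1$ of $Y$ with the following property. Let $Y_1\in\cU_1$ and $0<\delta\leq\delta_0$, and let $p,q$ lie outside the tube $\bigcup_{t\in[0,L]}B(\phi^{Y_1}_t(z),\delta)$. Suppose that the forward $Y_1$-orbit of $p$ and the backward $Y_1$-orbit of $q$ both meet $B(z,\delta/\beta)$. Then $q$ is on the forward orbit of $p$ for some vector field in $\cU$ equal to $Y_1$ outside the tube.
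\end{lemma}

The next lemma lists consequences of the connecting lemma for chains \cite{BC,Cr06}.

\begin{lemma}\label{lem.chains}
In (a) and (b), let $Y$ be $\Gamma$-avoiding Kupka-Smale.
\begin{enumerate}[(a)]
\item Suppose $y$ is attainable from $x$ by arbitrarily fine chains avoiding a fixed neighborhood of $\Gamma$. Then there are arbitrarily small perturbations, equal to $Y$ near $\Gamma$, with an orbit going from any given neighborhood of $x$ to any given neighborhood of $y$.
\item A nonsingular chain transitive set disjoint from $\Gamma$ is a Hausdorff limit of periodic orbits of vector fields $Y_n\to Y$, each equal to $Y$ near $\Gamma$.
\item Let $Y$ be weak Kupka-Smale, and let $c_1,c_2$ be critical elements, possibly equal, of one non-trivial class. Then an arbitrarily small perturbation creates a heteroclinic or homoclinic orbit from $c_1$ to $c_2$.
\end{enumerate}
\end{lemma}

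Items (a) and (b) are \cite[Lemma 2.3 and Corollary 2.4]{GXYZ}. There the perturbation is only required to vanish on $\Gamma$. Cutting it off in a small neighborhood of $\Gamma$ multiplies its $C^1$ norm by a bounded factor and keeps the orbit segment that was created. Item (c) is standard: one joins a point of $W^u(c_1)$ to a point of $W^s(c_2)$ by \cite{BC}, and applies Lemma \ref{lem.uniform} at these two points.

\subsection{Generic properties}

A generic point of a Baire space avoids the boundaries of any given countable family of open sets. So an open property that can be obtained from a generic vector field by arbitrarily small perturbations already holds for that vector field. We refer to this as {\em the Baire argument}. The properties to which we apply it are indexed by a countable basis of $M$, by rational constants, and by local continuations of hyperbolic critical elements.

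The class $C(\si_Y)$ of a hyperbolic singularity is upper semi-continuous in $Y$. The following facts are known; see \cite{BC}, \cite[Section 3.9]{GYZ}, \cite[Theorem 8.2]{CY} and, for the last one, \cite{PYY}.

\begin{lemma}\label{lem.generic}
A generic $X\in\xX^1(M)$ has the following properties, for each singularity $\si$.
\begin{enumerate}[(G1)]
\item $X$ is Kupka-Smale and its saddle values are nonzero. A class containing a periodic orbit is the homoclinic class of that orbit.
\item $Y\mapsto C(\si_Y)$ is continuous at $X$. If $\rho\in C(\si)$ is a singularity, then $\rho_Y\in C(\si_Y)$ for all $Y$ near $X$.
\item If $C(\si)$ is non-trivial and $\dim W^u(\si)=1$, then $C(\si)$ is Lyapunov stable.
\item If $C(\si)$ is Lyapunov stable, then it equals $\overline{W^u(\si)}$ and has arbitrarily small trapping neighborhoods. Moreover $C(\si_Y)$ is Lyapunov stable for all weak Kupka-Smale $Y$ near $X$.
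\item A non-trivial Lyapunov stable singular hyperbolic class is an attractor and contains a periodic orbit.
\end{enumerate}
\end{lemma}

In Section \ref{sect.ls} we follow \cite{GY,GXYZ} in freezing some connecting orbits and arguing generically away from them. For a compact invariant set $\Gamma$ of $Y_0$, put
\[\xY(Y_0,\Gamma)=\overline{\{Y\in\xX^1(M): Y=Y_0\text{ on some neighborhood of }\Gamma\}}.\]
This is a Baire space, and it is stable under perturbations vanishing near $\Gamma$. Its elements have the same $1$-jet along $\Gamma$. A generic element is $\Gamma$-avoiding Kupka-Smale: the proof of \cite[Theorem 1.1]{GXYZ} applies unchanged, with bump functions equal to $1$ near $\Gamma$.

\section{Singular cycles}\label{sect.cycles}

We prove Theorem \ref{thm.cycle} by unfolding a homoclinic loop of $\si$. By the work of Shilnikov \cite{Sh68,Sh70}, this creates a periodic orbit $\gamma$ whose unstable manifold crosses $W^s(\si)$; we redo the computation in the form we need. The new point is the connection from $\si$ to $\gamma$ when the leading eigenvalue is real. Since $C(\si)$ is robustly non-trivial, $W^u(\si)$ must still come back after the loop is broken. We show that it passes near a point {\em off the loop} where $W^s(\gamma)$ also accumulates, and we apply Lemma \ref{lem.uniform} there.

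\subsection{Preliminaries on the local dynamics}\label{sect.local}

Let $\sv(\si)>0$. For an open and dense set of vector fields, the eigenvalues of $\si$ nearest to the imaginary axis are one simple real eigenvalue $\lambda=-a$ (the {\em real case}) or one simple pair $\lambda=-a+i\omega$, $\bar\lambda$ (the {\em complex case}), with $a>0$.

We say that $Y$ is in {\em normal form} if it is $C^\infty$ and, in a chart at $\si$, is given by
\[\dot w=Aw,\qquad \dot z=\lambda z,\qquad \dot y=By\]
on a neighborhood of the box $\BB=\{|w|,|z|,|y|\leq 1\}$. Here $z$ is real or complex according to the case, $y\in\RR^u$ with $u=\dim W^u(\si)$, and $w$ may be absent. The Euclidean norms are chosen so that $\|\e^{At}\|,\|\e^{-Bt}\|\leq\e^{-bt}$ for $t\geq0$, with $b>a$. We fix
\[1<\alpha<\kappa:=b/a.\]
Given finitely many orbits connecting hyperbolic critical elements, we can approximate $Y$ by a vector field in normal form and then restore the connections by elementary perturbations. Rescaling the chart makes $\BB$ as small as we wish.

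An orbit that enters $\BB$ at $(w,z,y)$ and leaves after time $\tau$ at a point $(w',z',\theta)$ of the {\em exit face} $\{|y|=1\}$ satisfies
\begin{equation}\label{eq.passage}
w'=\e^{A\tau}w,\qquad z'=\e^{\lambda\tau}z,\qquad y=\e^{-B\tau}\theta .
\end{equation}
In the real case the strong stable manifold $W^{ss}(\si)$, locally $\{z=0,y=0\}$, cuts $W^s(\si)$ into two {\em sides}. The closure of the positive side enters $\BB$ through
\[\Delta^+=\{(w,z,0): z\geq 0,\ \max(|w|,z)=1\}.\]

\begin{lemma}\label{lem.passage}
In the real case, let $D_n=\{(w',\zeta_n(w'),\vartheta_n(w')):|w'|\leq r\}$ be uniformly Lipschitz graphs in the exit face, with $\zeta_n(0)>0$ and $\zeta_n(0)\to0$. Then each point of $\Delta^+$ is a limit of points $x_n$ whose forward orbits cross $\BB$ and leave it through $D_n$.
\end{lemma}

\begin{proof}
It suffices to treat $(w,z,0)\in\Delta^+$ with $z>0$. The function $\tau\mapsto \e^{-a\tau}z-\zeta_n(\e^{A\tau}w)$ has a negative limit at $+\infty$. Since $b>a$, it is positive at any fixed large $\tau_0$ once $n$ is large. So it vanishes at times $\tau_n\to\infty$. Take $x_n=(w,z,\e^{-B\tau_n}\vartheta_n(\e^{A\tau_n}w))$.
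\end{proof}

We write return maps in Shilnikov's cross form; see \cite{SSTC}.

\begin{lemma}\label{lem.cross}
Let $P=P^s\times P^u$ be a product of compact convex bodies in a cross-section, with a maximum norm. Let $\Psi=(\Psi^s,\Psi^u):P\to\operatorname{int}P$ be $C^1$ with $\|D\Psi\|<1$. Suppose that the return map sends $(v,\Psi^u(v,\bar y))$ to $(\Psi^s(v,\bar y),\bar y)$ for all $(v,\bar y)\in P$, and let $P'$ be the set of these images.

Then the fixed point of $\Psi$ lies on a hyperbolic periodic orbit $\gamma$ of index $\dim P^s$. The manifold $W^s(\gamma)$ contains a $1$-Lipschitz graph over $P^s$. The points whose whole backward orbit under the return map lies in $P'$ form a $1$-Lipschitz graph over $P^u$, contained in $W^u(\gamma)$. Both graphs depend continuously on $\Psi$.
\end{lemma}

\begin{proof}
The orbits in question are the solutions of $(v_{k+1},y_k)=\Psi(v_k,y_{k+1})$. Apply the contraction principle to forward sequences with $v_0$ given, and to backward sequences with $y_0$ given. The linearized relation gives invariant contracted and expanded cones, hence hyperbolicity.
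\end{proof}

In our applications $\partial_v\Psi^s=o(1)$, $\partial_{\bar y}\Psi^s=O(1)$ and $D\Psi^u=o(1)$. So $\Psi$ is a contraction for the norm $\max(|v|,K'|y|)$, where $K'$ is any sufficiently large constant.

\subsection{Proof of Theorem \ref{thm.cycle}}

As $\cU$ may be replaced by any nonempty open subset, it suffices to find one cycle in $\cU$. We may assume that all of $\cU$ is in the real case or all of it is in the complex case. By Lemma \ref{lem.chains}(c), the vector fields with a homoclinic loop of $\si$ are dense in $\cU$. After an elementary perturbation the loop does not lie in the strong stable manifold tangent to the $w$-space.

In the real case, label the two sides continuously on $\cU$, shrinking $\cU$ if needed. If loops returning through one side are not dense, then loops returning through the other are dense in some open subset. So we may assume that
\begin{equation}\label{eq.dense}
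\text{loops returning through the positive side occur densely in }\cU .
\end{equation}

In either case take $Y_0\in\cU$ in normal form with such a loop, and let $\Gamma$ be the closure of the loop. Taking $\BB$ small, the loop leaves $\BB$ at $(0,0,\theta_0)$ and first returns at $p_0=(w_0,z_0,0)$, with $|w_0|<1$ and $|z_0|=1$. Let $G$ be the holonomy along this arc, from the exit face to $\{|z|=1\}$.

\subsubsection{The complex case}

Use coordinates $(v,y)$ on $\{|z|=1\}$, where $v=(w,\varphi)$ and $z=\e^{i\varphi}$. Thus $p_0=(v_0,0)$ with $v_0=(w_0,\varphi_0)$. After an elementary perturbation, the derivative $\partial y/\partial(z',\theta)$ of $G$ has rank $u$ and is injective on the $\theta$-space. Its kernel projects onto a line in the $z'$-plane. Rotating the coordinate $z$, we make this line the imaginary axis. Write $z'=z_1+iz_2$. By the implicit function theorem, the relation $G(w',z',\theta)=(\bar v,\bar y)$ takes the form
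\[z_1=g_1(w',z_2,\bar y),\qquad\theta=g_2(w',z_2,\bar y),\qquad\bar v=h(w',z_2,\bar y),\]
with $g_1(0)=0$ and $\partial_{z_2}g_1(0)=0$.

Take a large $\tau_0$ with $\cos(\omega\tau_0+\varphi_0)=0$, and set $r=\e^{-a\tau_0}$. For $\mu\in\RR^u$ with $|\mu|\leq r^\alpha$, let $Y_\mu$ be an elementary perturbation with holonomy $G+(0,\mu)$. Put
\[P=\{|w|\leq1,\ |\varphi-\varphi_0|\leq1\}\times\{|y|\leq r^\alpha\}.\]
For $(v,\bar y)\in P$, the passage time $\tau$ has to solve
\[\cos(\omega\tau+\varphi)=\e^{a\tau}g_1\big(\e^{A\tau}w,\ \e^{-a\tau}\sin(\omega\tau+\varphi),\ \bar y-\mu\big).\]
On the interval $|\omega(\tau-\tau_0)|\leq2$, the right side and its derivatives in $\tau$ and $v$ are $o(1)$ as $r\to0$, while its derivative in $\bar y$ is $O(1/r)$. The left side has exactly one zero there, which is simple and away from the endpoints. So there is a unique solution, with $\partial_v\tau=O(1)$ and $\partial_{\bar y}\tau=O(1/r)$.

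Let $\Psi=(h,\e^{-B\tau}g_2)$, evaluated at this solution. Then $\Psi^s\to v_0$, $\partial_v\Psi^s=O(r)$, $\partial_{\bar y}\Psi^s=O(1)$, $\Psi^u=O(r^\kappa)$ and $D\Psi^u=O(r^{\kappa-1})$. Lemma \ref{lem.cross} gives a periodic orbit $\gamma_\mu$ of index $\ind(\si)-1$. Its unstable graph crosses $\{y=0\}\subset W^s(\si)$ transversely. Its stable graph $y=s_\mu(v)$ is continuous in $\mu$, with $|s_\mu|\leq r^\alpha$. By Brouwer's theorem, $\mu=s_\mu(v_0)$ for some $\mu$. Since $(v_0,\mu)\in W^u(\si)$ for $Y_\mu$, this gives the cycle.

\subsubsection{The real case: unfolding the loop}

Now $z_0=1$. After an elementary perturbation $\partial y/\partial(z',\theta)$ is invertible. For small $\mu>0$, let $Y_\mu\in\cU$ be an elementary perturbation with holonomy $G_\mu(w',z',\theta)=G(w',z'-\mu,\theta)$, so that $Y_\mu\to Y_0$. The relation $G_\mu(w',z',\theta)=(\bar w,\bar y)$ takes the form
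\begin{equation}\label{eq.global}
z'=\mu+g_1(w',\bar y),\qquad \theta=g_2(w',\bar y),\qquad \bar w=h(w',\bar y),
\end{equation}
with $g_1(0)=0$ and $h(0)=w_0$. Let $K$ bound the derivatives of $g_1,g_2,h$.

Put $P_\mu=\{|w|\leq1\}\times\{|y|\leq\mu^\alpha\}\subset\{z=1\}$. For $z'=\e^{-a\tau}\in[\mu/2,2\mu]$, the matrices $\e^{A\tau}$ and $\e^{-B\tau}$ are $O(\mu^\kappa)$, and their derivatives in $z'$ are $O(\mu^{\kappa-1})$. Hence for $(w,\bar y)\in P_\mu$ the equation
\begin{equation}\label{eq.z}
z'=\mu+g_1(\e^{A\tau}w,\bar y)
\end{equation}
has a unique solution in $[\mu/2,2\mu]$, and this solution has bounded derivatives. The map $\Psi=(h,\e^{-B\tau}g_2)$ then satisfies the assumptions of Lemma \ref{lem.cross}. We obtain a set $P'_\mu$, which shrinks to $p_0$ as $\mu\to0$, and a periodic orbit $\gamma_\mu$ of index $\ind(\si)-1$. As $\mu\to0$, the following hold.
\begin{enumerate}[(i)]
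\item $W^u(\gamma_\mu)$ crosses $W^s(\si)$ transversely along an orbit whose closure, which includes $\gamma_\mu$, converges to $\Gamma$.
\item The distance from any point of $\Delta^+$ to $W^s(\gamma_\mu)$ tends to $0$.
\end{enumerate}
For (i), intersect the unstable graph with $\{y=0\}$. For (ii), note that the stable graph $y=s_\mu(w)$ has Lipschitz constant $1/K'<1/(2K)$ in the original norms. So we can solve $\bar y=s_\mu(h(w',\bar y))$ for $w'$ in a fixed ball. By \eqref{eq.global}, the preimage of the stable graph under $G_\mu$ contains a uniformly Lipschitz graph over this ball, with $z'=\mu+O(\mu^\alpha)>0$ at $w'=0$. Now apply Lemma \ref{lem.passage}.

\subsubsection{The real case: closing the cycle}

Let $Q_\mu$ be the set of limits of sequences $x_n\in W^u(\si_{Z_n})$, over all sequences of vector fields $Z_n\to Y_\mu$. It is compact and $Y_\mu$-invariant. Local stable and strong stable manifolds vary continuously, so \eqref{eq.dense} gives
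\[Q_\mu\cap\Delta^+\neq\emptyset .\]

Suppose first that $\gamma_\mu\subset Q_\mu$ for some small $\mu$. Then orbits of $W^u(\si_{Z_n})$ enter an isolating neighborhood of $\gamma_\mu$ and stay there for longer and longer times. Their entry points accumulate at a point $x\in W^s(\gamma_\mu)\setminus\gamma_\mu$. For $Z_n$, the stable manifold of the continuation of $\gamma_\mu$ also passes near $x$. Lemma \ref{lem.uniform}, for $Y_\mu$ at $x$, joins the two manifolds by an arbitrarily small perturbation. The transverse intersection in (i) persists, and we are done.

So we assume that $\gamma_\mu\not\subset Q_\mu$ for all small $\mu$.

\begin{lemma}\label{lem.off-loop}
There are $\mu_n\to0$ and points of $Q_{\mu_n}$ converging to a point $x_*\in\Delta^+\setminus\{p_0\}$.
\end{lemma}

\begin{proof}
Start from a point of $Q_\mu\cap\Delta^+$. As long as the current point lies in $P'_\mu$, replace it by its preimage in $P_\mu$. This process stops, since otherwise the point lies in $W^u(\gamma_\mu)$ and $\gamma_\mu\subset Q_\mu$. We obtain
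\[x_\mu\in Q_\mu\cap(\Delta^+\cup P_\mu),\qquad x_\mu\notin P'_\mu .\]
As $\mu\to0$, the accumulation points of $x_\mu$ lie in $\Delta^+$. So we may assume $x_\mu\to p_0$. Then $x_\mu=(\bar w,1,\bar y)$ with $|\bar y|\leq\mu^\alpha$. By \eqref{eq.global}, the point $(w',z',\theta)=G_\mu^{-1}(x_\mu)$ satisfies
\begin{equation}\label{eq.back}
|z'-\mu|\leq K|w'|+K\mu^\alpha .
\end{equation}
Thus $(w',z')$ is nonzero and tends to $0$. The backward orbit therefore leaves $\BB$ after a time $\tau\to\infty$, at a point $x'_\mu=(w,z,y)\in Q_\mu$ with $\max(|w|,|z|)=1$ and $y\to0$. By \eqref{eq.passage} and \eqref{eq.back},
\[\e^{-a\tau}z=z'\geq-K|w'|\geq-K\e^{-b\tau}.\]
Hence $\liminf z\geq0$, and the accumulation points of $x'_\mu$ lie in $\Delta^+$.

If $z=1$, then $|w'|\leq (z')^\kappa$, and \eqref{eq.back} forces $z'\in[\mu/2,2\mu]$ for small $\mu$. Then $z'$ is the solution of \eqref{eq.z} for $(w,\bar y)$, so $x_\mu\in P'_\mu$, which is false. Hence $|w|=1$ for small $\mu$, and any accumulation point of $x'_\mu$ differs from $p_0$.
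\end{proof}

The point $x_*$ lies in $W^s(\si)\setminus\Gamma$ for $Y_0$. Take the constants of Lemma \ref{lem.uniform} for $Y_0$, $x_*$ and $\cU$. Choose $\delta$ and $\cU_1$ so small that all the tubes avoid a fixed neighborhood $N$ of $\Gamma$. For $\mu=\mu_n$ with $n$ large, we have $Y_\mu\in\cU_1$, the closure of the orbit in (i) lies in $\operatorname{int}N$, and both $Q_\mu$ and $W^s(\gamma_\mu)$ meet $B(x_*,\delta/\beta)$.

By the definition of $Q_\mu$, there is $Z\in\cU_1$ arbitrarily close to $Y_\mu$ such that $W^u(\si_Z)$ meets this ball. The stable manifold of the continuation $\gamma$ of $\gamma_\mu$ meets it too. On the two orbits so obtained choose $p\in W^u(\si_Z)$ with backward orbit in $N$, and $q\in W^s(\gamma)$ with forward orbit in $N$. Lemma \ref{lem.uniform} joins $p$ to $q$ without changing $Z$ on $N$. The resulting vector field lies in $\cU$ and has the required cycle. This proves Theorem \ref{thm.cycle}. \qed

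\subsection{Proof of Theorems \ref{thm.horseshoe} and \ref{thm.palis}}

\begin{proof}[Proof of Theorem \ref{thm.horseshoe}]
Let $W$ be an open neighborhood of $C(\si)$. We may take it to be a finite union of basic open sets. By (G2), $C(\si_Y)$ is non-trivial and contained in $W$ for all $Y$ near $X$. Reversing time if necessary, $\sv(\si)>0$. Theorem \ref{thm.cycle} gives $Y$ arbitrarily close to $X$ with a periodic orbit $\gamma$, an orbit $m$ from $\gamma$ to $\si$, and an orbit $\ell$ from $\si$ to $\gamma$. These lie in $C(\si_Y)\subset W$.

Put $Y$ in normal form with a small box. Let $m$ enter $\BB$ at $(w_1,z_1,0)$, and let $\ell$ leave it at $(0,0,\theta_1)$. By \eqref{eq.passage} there is an orbit segment in $\BB$ from $(w_1,z_1,\e^{-B\tau}\theta_1)$ to $(\e^{A\tau}w_1,\e^{\lambda\tau}z_1,\theta_1)$. As $\tau\to\infty$, its endpoints tend to those two points. Elementary perturbations along $m$ and $\ell$ make this segment part of a homoclinic orbit of $\gamma$ in $W$. One more perturbation makes the homoclinic orbit transverse. This property is open, so it holds for $X$ by the Baire argument.
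\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.palis}]
Both properties are open. Let $X$ be generic and not approximated by vector fields with a transverse homoclinic orbit of a periodic orbit. We show that $X$ is Morse-Smale. By Theorem \ref{thm.horseshoe}, the class of each singularity is trivial.

Homoclinic tangencies and heterodimensional cycles of periodic orbits yield transverse homoclinic orbits after perturbation, so $X$ is away from both. For generic vector fields away from both, with singularities allowed elsewhere in $M$, Xiao-Zheng \cite[Theorems 2 and 3]{XZ} proved the following. A non-trivial class without singularities either is a homoclinic class, or contains a minimal set lying in the closure of the non-trivial homoclinic classes. Neither can occur for $X$.

So every class is a hyperbolic critical element. There are finitely many. Otherwise a sequence of distinct classes would converge to a chain transitive set, hence to a hyperbolic critical element, which is locally maximal. Since $X$ is Kupka-Smale, it is Morse-Smale.
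\end{proof}

\section{Lyapunov stable chain recurrence classes}\label{sect.ls}

Let $X$ and $C(\si)$ be as in Theorem \ref{thm.h-class}, and put $j=\dim E=\ind(\si)-1$. By (G1) and (G5), it suffices to show that $C(\si)$ is singular hyperbolic or contains a periodic orbit of index larger than $j$. We assume that neither holds and derive a contradiction in three parts.
\begin{enumerate}
\item (Subsection \ref{sect.setting}) The assumption passes to nearby vector fields.
\item (Subsection \ref{sect.freeze}) Freezing a suitable connection makes $C(\si_Y)$ a homoclinic class.
\item (Subsection \ref{sect.contradiction}) The periodic orbits of this class must expand $F$ uniformly, and yet some of them do not.
\end{enumerate}

\subsection{The nearby vector fields}\label{sect.setting}

\begin{lemma}\label{lem.contracting}
The bundle $E$ is uniformly contracted, and each singularity in $C(\si)$ has index at least $j+1$.
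\end{lemma}

\begin{proof}
The space $E(\si)$ is contracted. So at a point of $W^u(\si)$, a vector outside $F$ grows exponentially in backward time. Hence $X\in F$ on $W^u(\si)$, and by (G4) on all of $C(\si)$. A nonsingular ergodic measure therefore has a zero exponent in $F$. If $\rho\in C(\si)$ is a singularity, the class contains a regular orbit of $W^s(\rho)$. A limit of the flow directions along it lies in $E^s(\rho)\cap F(\rho)$. By domination, all exponents in $E$ of all ergodic measures are negative, and $\ind(\rho)\geq j+1$.
\end{proof}

Choose a small open trapping neighborhood $W$ of $C(\si)$ and a small neighborhood $\cU$ of $X$ on which (G2) and (G4) apply. For $Y\in\cU$, the set $W$ is trapping, and its maximal invariant set $\Lambda_Y$ contains the non-trivial class $C_Y:=C(\si_Y)$. The singularities in $W$ are the continuations of those in $C(\si)$, and they lie in $C_Y$. The splitting $E\oplus F$ extends to $\Lambda_Y$, continuously in the point and in $Y$, with $E$ contracted and $Y\in F$. Each $x\in W$ has a local strong stable disk $W^{ss}_{loc}(x)$ of dimension $j$ and uniform size, depending continuously on $x$ and $Y$ \cite{HPS,AM}.

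After shrinking $\cU$, the following hold.
\begin{enumerate}[(P1)]
\item For no $Y\in\cU$ is the area of $2$-planes in $F$ uniformly expanded over $C_Y$.
\item If $Y\in\cU$ is weak Kupka-Smale, then $C_Y$ is Lyapunov stable and all its periodic orbits have index $j$.
\end{enumerate}
Indeed, uniform expansion of area over $C_Y$ is open in $Y$, by upper semi-continuity. So (P1) follows from the Baire argument. For (P2), note that periodic orbits in $W$ have index at least $j$. Suppose $\gamma'\subset C_Y$ has larger index. Then $\dim W^u(\si)+\dim W^s(\gamma')\geq d+1$, so Lemma \ref{lem.chains}(c) and an elementary perturbation create a transverse intersection of these manifolds. This is an open property. If it occurred arbitrarily close to $X$, it would hold for $X$. Then $C(\si)=\overline{W^u(\si)}$ would contain a periodic orbit of index larger than $j$, contrary to assumption.

\begin{lemma}\label{lem.lorenz}
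Each singularity $\rho\in C(\si)$ has index $j+1$ and positive saddle value.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm.cycle} to $\rho$, reversing time if $\sv(\rho)<0$. We get $Y\in\cU$ with a singular cycle in $C_Y$. Its periodic orbit has index $\ind(\rho)-1$ if $\sv(\rho)>0$, and $\ind(\rho)$ if $\sv(\rho)<0$. Keeping the cycle, we can make $Y$ weak Kupka-Smale. By (P2) this index is $j$, and Lemma \ref{lem.contracting} concludes.
\end{proof}

Thus, for $\cU$ small, all singularities in $W$ are in the real case of Subsection \ref{sect.local}, and area is expanded in $F(\rho)$. Since $Y\in F$, we have $C_Y\cap W^{ss}(\rho)=\{\rho\}$. The orbits in a side of $W^s(\rho)$ reach $\rho$ tangent to the weak stable direction, so they cross the strong stable disks of all points of that side close to $\rho$. This gives:
\begin{equation}\label{eq.side}
\text{if $x,x'$ lie in the same side, then }\phi_{t'}(x')\in W^{ss}_{loc}(\phi_t(x))\text{ for some }t,t'>0 .
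\end{equation}
Finally, let $\gamma\subset W$ be a periodic orbit of index $j$. Then $W^u(\gamma)$ has tangent space $F$. So its intersections with strong stable disks, and with stable manifolds of critical elements, are automatically transverse.

\subsection{Freezing a connection}\label{sect.freeze}

\begin{definition}
A compact invariant set $\Gamma=\{\si\}\cup\ell\cup H$ of $Y_0\in\cU$ is {\em admissible} if
\begin{itemize}
\item $H$ is a transitive, locally maximal hyperbolic set containing a periodic orbit $\gamma$ of index $j$;
\item $\ell$ is an orbit in $W^u(\si)\cap W^s(H)$;
\item $W^u(\gamma)\cap W^s(\si)\neq\emptyset$.
\end{itemize}
\end{definition}

Theorem \ref{thm.cycle} provides admissible sets with $H=\gamma$. We call $Y$ {\em $\Gamma$-generic} if it is generic in $\xY(Y_0,\Gamma)$ and close to $Y_0$. For such $Y$ the set $\Gamma\subset C_Y$ is still admissible, $Y$ is weak Kupka-Smale, and (P2) applies.

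\begin{lemma}\label{lem.relative}
Let $\Gamma$ be admissible and $Y$ be $\Gamma$-generic. Then:
\begin{enumerate}[(a)]
\item $C_Y=\overline{W^u(\gamma)}$ and $C_Y\subset\overline{W^s(\gamma)\cup W^s(\si)}$;
\item $W^u(\gamma)$ meets the stable manifold of each periodic orbit in $C_Y$, and each side of a singularity that intersects $C_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $S=\overline{W^s(\gamma)\cup W^s(\si)}$. It contains $W^s(H)$, and hence $\Gamma$. Let $x\in C_Y\setminus\Gamma$, and let $K$ be the compact set of all limits of points $\phi_{t_n}(x_n)$ with $x_n\to x$ and $t_n\geq0$.

We claim that $K$ meets $\Gamma$. Otherwise, take a compact neighborhood of $K$ disjoint from $\Gamma$, and stop finer and finer chains from $x$ to $\si$ when they first leave it. This gives a point $z\notin K$ attainable from $x$ by chains avoiding a neighborhood of $\Gamma$. By Lemma \ref{lem.chains}(a) and the Baire argument, $z\in K$, a contradiction.

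Let $N$ be a small compact neighborhood of $\Gamma$ with $x\notin N$. A chain transitive subset of $\Gamma$ lies in $\{\si\}$ or in $H$, and these two sets are locally maximal. Since $\omega$-limit sets and their Hausdorff limits are chain transitive, a forward orbit that stays in $N$ lies in $W^s(\si)\cup W^s(H)$. By the claim, orbits starting near $x$ enter $N$ and stay there arbitrarily long. Their entry points accumulate at some
\[z\in K\cap\partial N\cap\big(W^s(\si)\cup W^s(H)\big).\]
If $x$ is on the orbit of $z$, then $x\in S$. If not, apply Lemma \ref{lem.uniform} at $z$ with a tube avoiding $x$ and $\Gamma$. It joins a point arbitrarily near $x$ to a point far along the forward orbit of $z$. After this perturbation $W^s(\gamma)\cup W^s(\si)$ meets a prescribed neighborhood of $x$. By the Baire argument, $x\in S$.

The same proof for $-Y$ gives $C_Y\subset\overline{W^u(\gamma)\cup W^u(\si)}$. This set equals $\overline{W^u(\gamma)}$ by the inclination lemma, and it lies in $C_Y$ by Lyapunov stability. This proves (a).

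Item (b) is clear for periodic orbits in $H$. In the other cases, the stable manifold or side contains a non-critical point $z\in C_Y\setminus\Gamma$, and $z\in\overline{W^u(\gamma)}$ by (a). Lemma \ref{lem.uniform} at $z$ creates the intersection by a perturbation away from $\Gamma$. The intersection is transverse, so the Baire argument applies.
\end{proof}

We want to remove $W^s(\si)$ from (a). For this we arrange that $W^s(H)$ accumulates on $\ell$ from both sides of $W^u(\si)$.

\begin{proposition}\label{prop.h-class}
There are $Y_0\in\cU$ and an admissible set $\Gamma$ such that, for $\Gamma$-generic $Y$, the class $C_Y$ is the homoclinic class of $\gamma$.
\end{proposition}

\begin{proof}
{\em Step 1: a second connection.} Start with an admissible set $\Gamma_1=\{\si\}\cup\ell\cup\gamma$ and a $\Gamma_1$-generic $Y_1$. Pick $x\in W^u(\si)\setminus\Gamma_1$. It lies in $C_{Y_1}$, so it is accumulated by $W^s(\gamma)\cup W^s(\si)$. Lemma \ref{lem.uniform} at $x$ gives an arbitrarily small perturbation that keeps $\Gamma_1$ and has an orbit $\ell'\neq\ell$ from $\si$ to $\gamma$ or to $\si$.

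If $\ell'$ is a loop, then by upper semi-continuity of the class it returns through a side that intersects $C_{Y_1}$. Call this side positive. If $\ell'$ is not a loop, call positive any side of $\si$ that intersects $C_{Y_1}$. By Lemma \ref{lem.relative}(b), an orbit $m$ goes from $\gamma$ to the positive side, and it persists under the perturbation.

{\em Step 2: a horseshoe together with a connection.} Pass to normal form with a small box, keeping $\ell,\ell',m$. Along $W^u_{loc}(\si)$ the bundle $F$ is $\{w=0\}$. So near $\ell$, the manifold $W^s(\gamma)$ cuts the exit face in a graph over $w'$. By an elementary perturbation along $\ell$, translate this graph slightly in the positive $z'$-direction. By Lemma \ref{lem.passage}, $W^s(\gamma)$ now passes as close as we wish to the entry point of $m$, and to that of $\ell'$ if $\ell'$ is a loop. The orbits that do so cross $\BB$ and then stay near the former $\ell\cup\gamma$.

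An elementary perturbation along $m$ now creates a homoclinic orbit of $\gamma$, which is transverse. If $\ell'$ is a loop, another one along $\ell'$ sends it into $W^s(\gamma)$. So we have a horseshoe $H\supset\gamma$ and an orbit from $\si$ to $\gamma$, which we rename $\ell$. The manifolds $W^u(\gamma)$ and $W^s(\si)$ still intersect, by transversality.

{\em Step 3: a two-sided connection.} Shrink $\BB$ so that it avoids $H$ and $\ell$ does not return to it. Pull back along $\ell$ the local stable manifolds of the points of $H$ near $\gamma$. They cut the exit face in disjoint graphs over $w'$. The points of these graphs with $w'=0$ form a Cantor set $K\subset\RR^u$, in coordinates $\xi=(z',\theta)$ centered at the point of $\ell$. Thus $0\in K$.

Take $u$ independent linear forms close to the form $z'$. A real function on $K$ takes only countably many values at its local extrema. So only countably many points of $K$ are local extrema of all $u$ forms. Hence there are $\xi_1\in K$ arbitrarily near $0$ and one of the forms, $g$, such that $\xi_1$ is not a local extremum of $g|_K$.

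By an elementary perturbation along $\ell$, away from $H$, precompose the holonomy with an affine map of $\xi$ that is close to the identity, sends $0$ to $\xi_1$, and sends $\{z'=0\}$ to $\{g=g(\xi_1)\}$. Call the result $Y_0$. The new orbit $\ell$ lies in $W^s(H)$, so $\Gamma=\{\si\}\cup\ell\cup H$ is admissible. Moreover, the exit point of $\ell$ is a limit of points
\[(0,z_n^\pm,\theta_n^\pm)\in W^s(H),\qquad z_n^-<0<z_n^+,\]
whose forward orbits stay in any given neighborhood of $\Gamma$ when $n$ is large.

{\em Step 4: conclusion.} Let $Y$ be close to $Y_0$ and equal to it on a neighborhood of $\Gamma$. For large $n$ the points above still lie in $W^s(H)$. For small $\vep>0$, their backward orbits accumulate at $(0,\pm\vep,0)$. So $\overline{W^s(\gamma)}$ meets both sides of $\si$. This set is invariant, and it contains the local strong stable disks of its points in $W$. By \eqref{eq.side},
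\[W^s(\si)\subset\overline{W^s(\gamma)}.\]
This is a $G_\delta$ condition on $Y$, because $W^s_{loc}(\si)$ is continuous and $\overline{W^s(\gamma)}$ is lower semi-continuous. It holds densely near $Y_0$ in $\xY(Y_0,\Gamma)$, hence for $\Gamma$-generic $Y$.

Lemma \ref{lem.relative}(a) now gives $C_Y=\overline{W^u(\gamma)}\subset\overline{W^s(\gamma)}$. For $p\in W^u(\gamma)$, the strong stable disks of points of $W^s(\gamma)$ near $p$ cross $W^u(\gamma)$ near $p$. So the transverse homoclinic points of $\gamma$ are dense in $C_Y$.
\end{proof}

\subsection{Weak periodic orbits: the contradiction}\label{sect.contradiction}

Fix $\Gamma$ and a $\Gamma$-generic $Y$ as in Proposition \ref{prop.h-class}. In particular $C_Y$ is transitive. Let $\psi_t$ be the linear Poincar\'e flow, that is, the orthogonal projection of $\Phi_t$ to the normal bundle $\cN=Y^\perp$. Let $\mathrm{m}(\cdot)$ denote the conorm. For regular $x\in\Lambda_Y$ put
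\[f_T(x)=\frac1T\log \mathrm{m}\big(\psi_T|_{F(x)\cap\cN_x}\big).\]
The same formula makes sense for every vector field in $\cU$. The function is uniformly bounded, and at regular points it is jointly continuous in the point and the vector field. For a nonsingular ergodic measure $\nu$, let $\chi(\nu)$ be the smallest exponent of $\psi_t$ on $F\cap\cN$. By superadditivity,
\begin{equation}\label{eq.chi}
\int f_T\,\mathrm{d}\nu\leq\chi(\nu).
\end{equation}

The first lemma combines an argument of Ma\~n\'e \cite{Ma} with Lyapunov stability, as Potrie \cite{Po} does for diffeomorphisms. It uses Franks' lemma for flows (see \cite{BGV}). This says that a perturbation of $\psi_t$ along a periodic orbit, of size $\vep$ per unit time, is realized by a perturbation of $C^1$ size $O(\vep)$ that preserves the orbit and is supported arbitrarily near it.

\begin{lemma}\label{lem.strong}
There are an integer $T$ and a rational $\eta>0$ such that $f_T$ has mean at least $\eta$ on every periodic orbit in $C_Y\setminus\Gamma$ of period larger than $T^2$.
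\end{lemma}

\begin{proof}
Fix a small rational $\vep>0$ and put $\eta=\vep/2$. Suppose $\gamma'\subset C_Y\setminus\Gamma$ has period $\tau>T^2$ and mean less than $\eta$. Cut it into $k=\lfloor\tau/T\rfloor$ arcs of length $T$, the last one absorbing the remainder. Let $A_i$ be the corresponding maps on $F\cap\cN$. By averaging over the starting point, we can arrange that $\prod \mathrm{m}(A_i)\leq\e^{\eta\tau+CT}$, where $C$ depends only on $Y$.

Insert rotations of angle at most $\vep$ between the arcs, so that a given vector is stretched by each successive $A_i^{-1}$ by at least $c\|A_i^{-1}\|$. Here $c>0$ depends only on $\vep$ and $d$. A further rank one perturbation of size $\vep$ makes the trace of the inverse product at least $\vep$ times its norm in absolute value. Decreasing $c$, the spectral radius is then at least $c$ times the norm. Finally multiply the flow on $F\cap\cN$ by $\e^{-\vep t}$. The return map on $F\cap\cN$ now has an eigenvalue of modulus at most
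\[c^{-k-1}\e^{(\eta-\vep)\tau+CT}.\]
This is less than $1$ if $T$ is large, independently of $\gamma'$.

Franks' lemma gives $Y_n\in\cU$, equal to $Y$ outside neighborhoods shrinking to $\gamma'$, for which $\gamma'$ is hyperbolic of index larger than $j$. We have $Y_n\to Y$ in the $C^0$ topology. The local strong stable disks of $Y_n$ are uniformly Lipschitz graphs with uniform contraction rates. So they converge to those of $Y$.

By Lemma \ref{lem.relative}(b), a compact disk of $W^u(\gamma)$ crosses $W^{ss}_{loc}(p)$ for some $p\in\gamma'$. The closure of its backward orbit avoids $\gamma'$, so the disk is unaffected for large $n$. Hence $W^u(\gamma)$ meets $W^s(\gamma')$ transversely for $Y_n$. Make $Y_n$ weak Kupka-Smale by a small perturbation keeping $\Gamma$. The class of $\si$ then contains $\gamma$ and is Lyapunov stable, so it contains $\gamma'$. This contradicts (P2).
\end{proof}

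To find periodic orbits {\em inside} $C_Y$, we use the invariant open set
\[O=\operatorname{int}\{x\in M:\omega(x)\subset C_Y\}.\]
A periodic orbit that meets $O$ lies in $C_Y$. Let $\Xi$ be the set of points of $C_Y\setminus O$ that lie in the unstable manifold of no singularity.

\begin{lemma}\label{lem.basin}
All periodic orbits of $C_Y$ lie in $O$. The set $\Xi$ is compact, invariant and disjoint from $\Sing(Y)\cup\Gamma$. Every ergodic measure $\nu$ on $\Xi$ has $\chi(\nu)\leq0$.
\end{lemma}

\begin{proof}
If $W^{ss}_{loc}(x)$ crosses transversely a disk of dimension $\dim F$ contained in $C_Y$, then so do the disks of nearby points, and $x\in O$. By Lyapunov stability, $C_Y$ contains every point whose backward orbit approaches it. Hence $O$ contains $H$ and all periodic orbits of $C_Y$. By Lemma \ref{lem.relative}(b) and \eqref{eq.side}, it also contains $C_Y\cap W^s(\rho)\setminus\{\rho\}$ for each singularity $\rho$.

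Suppose points of $\Xi$ converge to a singularity $\rho$. Their backward orbits leave a small neighborhood of $\rho$ at points of $C_Y\setminus O$ which accumulate on $W^s(\rho)\setminus\{\rho\}$. This is impossible. So $\Xi$ is the maximal invariant subset of $C_Y\setminus O$ outside an open neighborhood of the singularities, and it is compact. It avoids $\Gamma$, since $\ell\subset W^u(\si)$ and $H\subset O$.

Suppose $\chi(\nu)>0$. By domination, $\nu$-almost every point has a local unstable manifold tangent to $F\cap\cN$ \cite{ABC,GY}. Flowing it for a short time gives a disk in $C_Y$ tangent to $F$. So the point lies in $O$, and $\nu$ is not supported on $\Xi$.
\end{proof}

For generic diffeomorphisms, weak periodic orbits inside homoclinic classes were obtained in \cite{BGY09,Wa}. In our setting the open set $O$ allows a direct argument.

\begin{lemma}\label{lem.weak}
For every integer $T\geq1$ and rational $\eta>0$, there is a periodic orbit in $C_Y\setminus\Gamma$ of period larger than $T^2$ on which $f_T$ has mean less than $\eta$.
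\end{lemma}

\begin{proof}
Call a periodic orbit in $W$ {\em weak} if it satisfies these two inequalities. Having a hyperbolic weak orbit through a given open set is an open property, and a periodic orbit can be made hyperbolic by a small perturbation. By the Baire argument it suffices to find a point of $O\setminus\Gamma$ that is accumulated by weak orbits of vector fields tending to $Y$ in $\xY(Y_0,\Gamma)$.

By (P1) and subadditivity, there is an ergodic measure $\nu$ on $C_Y$ whose two smallest exponents in $F$ have nonpositive sum. By Lemma \ref{lem.lorenz} it is nonsingular. Its exponents in $F$ are $0$ and those of $\psi_t$ on $F\cap\cN$. Hence $\chi(\nu)\leq0$. In particular $\nu(\Gamma)=0$, and by (P2) $\nu$ is not periodic.

\smallskip
{\em Case 1: $\nu(O)>0$.} We use the ergodic closing lemma \cite{Ma,We96}. For $\nu$-almost every $x$ and every $\vep>0$, it gives an arbitrarily small perturbation with a periodic orbit that $\vep$-shadows the orbit of $x$ over one period. The perturbation is supported in a set of the form $\bigcup_{t\in[-L,0]}\phi_t(B(x,\vep))$. Take $x\in O\setminus\Gamma$ typical for $\nu$. For small $\vep$ the support avoids the invariant set $\Gamma$. The periods tend to infinity and the periodic measures tend to $\nu$. Since $\nu(\Sing(Y))=0$, the means of $f_T$ tend to $\int f_T\,\mathrm{d}\nu\leq0$. So these orbits are weak.

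\smallskip
From now on $\nu(O)=0$. By recurrence, $\nu(\Xi)=1$, so $\Xi\neq\emptyset$. By Lemma \ref{lem.basin} and \eqref{eq.chi}, there are $t_0>0$ and a compact neighborhood $V$ of $\Xi$ in $C_Y$ such that
\begin{equation}\label{eq.V}
\frac1{t_0}\int_0^{t_0}f_T(\phi_t(x))\,\mathrm{d}t<\frac\eta2\qquad\text{for all }x\in V .
\end{equation}
We take $V$ disjoint from $\Sing(Y)\cup\Gamma$ and from all periodic orbits of period at most $T^2$. Inequality \eqref{eq.V} persists for $Y'$ near $Y$ and $x\in\Lambda_{Y'}$ near $V$.

\smallskip
{\em Case 2: some chain transitive subset of $V$ meets $O$.} Lemma \ref{lem.chains}(b) approximates it by periodic orbits of perturbations. These are weak by the choice of $V$.

\smallskip
{\em Case 3: no chain transitive subset of $V$ meets $O$.} Homoclinic orbits of $\gamma$ pass arbitrarily close to $\Xi$. Take maximal segments $I_n\subset V$ of these orbits, passing closer and closer to $\Xi$. Their durations tend to infinity. Let $I_n$ go from $x_n$ to $y_n$. We may assume that $x_n\to x$, $y_n\to y$, and $I_n\to I\subset V$ in the Hausdorff topology.

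The points $x,y$ lie on the boundary of $V$ in $C_Y$, so they are not in $\Xi$. The set $I$ contains the forward orbit of $x$ and the backward orbit of $y$. A point of $V\setminus\Xi$ whose backward orbit stays in $V$ belongs to $O$. Therefore $y\in O$, and neither $x$ nor $y$ lies in a chain transitive subset of $V$. In particular they are not periodic, and $x\neq y$.

No arc $\phi_{[0,s]}(y)$ with $s>0$ lies in $I$. Otherwise this arc, followed by the part of $I_n$ from near $\phi_s(y)$ to $y_n$, would form closed pseudo-orbits converging to a chain transitive subset of $V$ through $y$. The same holds for arcs $\phi_{[-s,0]}(x)$. So we can choose $z_1\notin I$ on the forward orbit of $y$, and $z_2\notin I$ on the backward orbit of $x$.

We claim that there is $Y'$ arbitrarily close to $Y$, equal to $Y$ near $I\cup\Gamma$, with an orbit arc $J$ from $y$ to $x$. If $Y$ has such an arc, take $Y'=Y$. Assume it does not. Each point of $I$ either has its whole backward orbit in $I$, or lies on the forward orbit of $x$. Hence the forward orbit of $z_1$ avoids $I$. Symmetrically, so does the backward orbit of $z_2$. These two half-orbits also avoid each other and $\Gamma$.

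Take the constants $\beta,\delta,\cU_1$ of Lemma \ref{lem.uniform} at $z_2$ for reversed time, so small that the closures of the tubes avoid $I\cup\Gamma$. By transitivity, some $q\in B(z_2,\delta/\beta)$, as near $z_2$ as we wish, has a dense backward orbit in $C_Y$. Apply Lemma \ref{lem.uniform} at $z_1$, with a thin tube, to join $y$ to $q$. We take this perturbation in $\cU_1$, and so small that the backward orbit of $x$ still meets $B(z_2,\delta/\beta)$. A second application, at $z_2$, joins $y$ to $x$. This proves the claim.

The arc $J$ is not contained in $I$, since it would then be an arc of $Y$ in $I$ starting at $y$. Take a small flow box around a point of $J\setminus I$, disjoint from $I\cup\Gamma$ and crossed once by $J$. For large $n$, the segment $I_n$ is an orbit segment of $Y'$. Its two extensions follow $J$ and reach the two ends of the box at points converging to $J$. An elementary perturbation, of size tending to zero, closes it up.

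The resulting periodic orbits consist of $I_n$ and an arc of bounded duration. They lie in $W$, because $W$ is trapping. By \eqref{eq.V} they are weak for large $n$. They pass through $y_n\to y\in O\setminus\Gamma$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.h-class}]
Lemmas \ref{lem.strong} and \ref{lem.weak} contradict each other. So $C(\si)$ is singular hyperbolic or contains a periodic orbit of index at least $j+1=\ind(\si)$. The remaining assertions follow from (G5) and (G1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.codim-two}]
Since $E^s$ is contracted, we have $X\in F$ on $C(\si)$ and $E^u(\si)\subset F(\si)$. As in Lemma \ref{lem.contracting}, $F(\si)$ also contains a stable direction. Hence $\dim W^u(\si)=1$ and $\dim E^s=d-2=\ind(\si)-1$. By (G3) the class is Lyapunov stable, so Theorem \ref{thm.h-class} applies. A periodic orbit of index $d-1$ is a sink and cannot lie in $C(\si)$. So the first alternative holds.
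\end{proof}

\end{document}
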